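\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb,amsmath,geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremdual}{Theorem \ref{dual}}
\newtheorem*{theoremdet}{Theorem \ref{det}}
\newtheorem*{theoremrigid}{Theorem \ref{rigid}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
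\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title[Derived equivalences of generalised Kummer varieties]{Dual tori, sectors and derived equivalences of generalised Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Namikawa asked whether the generalised Kummer varieties of an abelian surface and of its dual are derived equivalent. We give counterexamples in every dimension $2n-2\geq 4$. More generally we decide, for any two complex abelian surfaces, whether their generalised Kummer varieties are derived equivalent: this happens exactly when some derived equivalence of the surfaces carries a point to an object whose Euler characteristic is prime to $n$. The obstruction lies in odd topological $K$-theory, and is found by comparing a lattice with its dual on the fixed set of a reflection in the Weyl group of type $A_{n-1}$. As a further application we exhibit abelian surfaces which are determined by the derived category of a generalised Kummer variety, although not by their own.
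\end{abstract}

\maketitle

\section*{Introduction}

Generalised Kummer varieties give one of the two known infinite series of hyperk\"ahler manifolds. For a complex abelian surface $A$ and a fixed integer $n$, the variety $\K(A)$ is the fibre over the origin of the summation map $A^{[n]}\to A$ on the Hilbert scheme of $n$ points. It has dimension $2n-2$. Namikawa \cite{Na} observed that $\K(A)$ and $\K(\hat A)$ have Hodge isometric second cohomology but need not be birational, and he asked whether they are derived equivalent. The surfaces $A$ and $\hat A$ always are, so this is part of the general problem of deciding when $D^b(\K(A))\simeq D^b(\K(B))$.

In the neighbouring cases nothing is lost on passing from the surface to the higher dimensional variety. Ploog \cite{Pl} proved that derived equivalent surfaces have derived equivalent Hilbert schemes, and Beckmann \cite{Be} established the converse for K3 surfaces. For $n=2$, Hosono, Lian, Oguiso and Yau \cite{HLOY} showed that derived equivalent abelian surfaces have isomorphic Kummer surfaces. For $n\geq3$, Magni \cite{Mag} answered Namikawa's question positively when $n$ is odd and $A$ has a polarisation of degree prime to $n$, and Yang \cite{Ya} lifted further equivalences from the surfaces. Recently Donovan, Wang and Zhang \cite{DWZ} proved that birational varieties of generalised Kummer type are derived equivalent. These results on Kummer varieties all construct equivalences. We know of no earlier example of derived equivalent abelian surfaces whose generalised Kummer varieties are inequivalent.

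Here we solve the general problem. Following Orlov \cite{Or}, an isomorphism
\[
f=\begin{pmatrix}a&b\\c&d\end{pmatrix}:A\times\hat A\to B\times \hat B
\qquad\text{is \emph{isometric} if}\qquad
f^{-1}=\begin{pmatrix}\hat d&-\hat b\\-\hat c&\hat a\end{pmatrix}.
\]

\begin{theorem}\label{main}
Let $n\geq3$ and let $A,B$ be complex abelian surfaces. The following are equivalent.
\begin{enumerate}
\item The varieties $\K(A)$ and $\K(B)$ are derived equivalent.
\item Some equivalence $D^b(A)\to D^b(B)$ takes the skyscraper sheaf $\cO_0$ to an object whose Euler characteristic is prime to $n$.
\item There is an isometric isomorphism $A\times\hat A\to B\times\hat B$ whose component $b:\hat A\to B$ is divisible by $n$.
\end{enumerate}
When these hold there is an isogeny $A\to B$ of degree prime to $n$.
\end{theorem}

\noindent The implication (3)$\Rightarrow$(1) is close to the constructions of Magni and Yang, and we include a short proof valid for all $n$. The main new assertion is (1)$\Rightarrow$(2).

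\bigskip

Write $T_A$ for the transcendental lattice of $A$, and define the degree of a polarisation to be its Euler characteristic. For $B=\hat A$ we find that Magni's hypothesis cannot be weakened:

\def\thmdual{Let $n\geq3$. Suppose that $n$ is odd, or that $T_A$ has no Hodge isometry of order $8$. Then $\K(A)$ and $\K(\hat A)$ are derived equivalent if and only if $A$ has a polarisation of degree prime to $n$.}
\begin{theorem}\label{dual}\thmdual\end{theorem}

\noindent A very general surface with a polarisation of type $(1,n)$ therefore answers Namikawa's question in the negative.

\bigskip

Our setting resembles that of the work of Niblo, Plymen and Wright \cite{NPW} on Langlands dual tori. They compare the actions of a Weyl group on two dual tori one fixed set, or \emph{sector}, at a time. They prove that the component groups of the fixed sets are dual, and use this to follow the centre of the Lie group through each sector. Now $\K(A)$ resolves $(A\otimes Q)/W$, where $Q$ is the root lattice of type $A_{n-1}$ and $W=S_n$. The dual torus is $\hat A\otimes P$, with $P$ the weight lattice, so Namikawa's question asks whether the derived category can distinguish $Q$ from $P$. We show that it can. In the sector of a reflection the whole centre $P/Q$ survives in the discriminant of the fixed lattice, and this makes the lattice $L$ of Mukai vectors of $K^1(\K(A))$ asymmetric at each prime dividing $n$.

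To state the asymmetry, let $\fg=\so(\tH)$ be the Looijenga--Lunts--Verbitsky algebra of $\K(A)$. Here $\tH$ is a rational quadratic space of dimension $9$ containing $H^2(A,\Z)$. Let $G_p\subset SO(\tH\otimes\Q_p)$ be the group of isometries induced by those automorphisms of $L\otimes\Z_p$ which normalise $\fg\otimes\Q_p$.

\def\thmdet{Let $n\geq 3$ and let $p$ be a prime dividing $n$. Every element of $G_p$ which preserves $H^2(A,\Z_p)$ acts on it with determinant $1$.}
\begin{theorem}\label{det}\thmdet\end{theorem}

The natural Hodge isometry between $H^2(A,\Z)$ and $H^2(\hat A,\Z)$ has determinant $-1$, which indicates how this will be used. Markman \cite{Mar} and O'Grady \cite{OG} have studied a related integral structure on $H^3(\K(A))$. Their results do not apply directly, since a derived equivalence need not respect cohomological degree. It does respect $\fg$, by a theorem of Taelman \cite{Ta}, and we follow Taelman and Beckmann in combining this fact with topological $K$-theory.

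\bigskip

Theorem \ref{main} also shows that $D^b(\K(A))$ can be a much finer invariant than $D^b(A)$.

\def\thmrigid{Let $n\geq3$. Suppose that $\NS(A)$ is generated by a polarisation of degree $D$, and that every prime factor of $D$ divides $n$. If $\K(A)$ and $\K(B)$ are derived equivalent then $A\cong B$.}
\begin{theorem}\label{rigid}\thmrigid\end{theorem}

From now on $n\geq3$ and $m=n-1$. The sections are as follows.
\setcounter{tocdepth}{1}
\tableofcontents

\section{Dual tori and their sectors}\label{sectors}

In this section we describe the two sectors which enter the argument, those of the identity and of a reflection.

\subsection{The fixed set of a reflection}

Let $\ft=\{z\in\R^n:\sum z_i=0\}$ with its standard inner product, let $Q=\ft\cap\Z^n$, and let $P$ be the dual lattice. Then $P/Q$ is cyclic of order $n$. The abelian variety
\[
X=A\otimes Q=\{(z_1,\dots,z_n)\in A^n:\textstyle\sum z_i=0\}
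\]
is $W$-equivariantly homeomorphic to $(\ft/Q)^4$, and the Hilbert--Chow map $\K=\K(A)\to X/W$ is a crepant resolution.

For $w\in W$ put $\fx_w=(1-w)\ft$. The component groups $F_w$ and $F_w^\vee$ of the fixed sets of $w$ in $\ft/Q$ and $\ft/P$ have character groups
\[
(P\cap\fx_w)/(1-w)P\qquad\text{and}\qquad (Q\cap\fx_w)/(1-w)Q
\]
respectively, and $F_w$ is Pontryagin dual to $F_w^\vee$ \cite[Theorem 2]{NPW}. Let $s$ be the transposition $(12)$.

\begin{lemma}\label{disc}
The fixed set $X^s$ is the connected torus $A\otimes Q^s$, and $Q^s$ has index $2n$ in its dual lattice.
\end{lemma}

\begin{proof}
Let $\rho$ be the root of $s$. As $n\geq3$, some root has inner product $1$ with $\rho$, so $(1-s)Q=\Z\rho=Q\cap\fx_s$. Thus $F_s^\vee$ is trivial, and by duality so is $F_s$. Hence $X^s$ is connected and $P\cap\fx_s=(1-s)P=\Z\rho$.

The dual of $Q^s$ is $\pi P$, where $\pi$ is the orthogonal projection onto $\ft^s$. We have just seen that $\pi$ has the same kernel on $P$ as on $Q$, so $[\pi P:\pi Q]=[P:Q]=n$. Finally $[\pi Q:Q^s]=[Q:Q^s\oplus\Z\rho]=2$.
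\end{proof}

On $X^s$ we write $z_0$ for $z_1=z_2$, so that $2z_0+z_3+\dots+z_n=0$.

\subsection{Tautological classes}

The identity sector provides, for each $x\in H^j(A,\Q)$, a class
\[
\mu(x)=\sum_i z_i^*x\in H^j(X/W,\Q).
\]
We use the same symbol for its pullbacks to $\K$ and $X^s$. Over the general point of $X^s$ the Hilbert--Chow map has fibre $\mathbb P^1$. The closure of this family in $X^s\times\K$ is a correspondence, which defines a map
\[
\nu:H^j(X^s,\Q)\to H^{j+2}(\K,\Q)
\]
linear over $H^*(X/W,\Q)$. By \cite{GS} we have $H^1(\K,\Q)=0$, and in degrees $2$ and $3$ these two sectors account for all the cohomology:
\begin{equation}\label{low}
H^2(\K,\Q)\cong H^2(A,\Q)\oplus\Q\delta,\qquad H^3(\K,\Q)\cong H^3(A,\Q)\oplus H^1(A,\Q).
\end{equation}
Here $2\delta$ is the exceptional divisor, and the other summands are embedded by $\mu$ and by $\nu z_0^*$.

Identify $K^*(A)$ with $H^*(A,\Z)$ by the Chern character. Let $\cZ\subset A\times\K$ be the universal subscheme, and for $x\in K^*(A)$ let $x^{[n]}\in K^*(\K)$ be the push-forward of $x\cdot[\cO_\cZ]$. Outside codimension $2$ the variety $\cZ$ is smooth and is simply ramified over $\K$ along a divisor $\cZ_1$, so $\ch(\cO_\cZ)=[\cZ]-\frac12[\cZ_1]+\cdots$. The correspondence defining $\nu$ covers $\cZ_1$ with degree $(n-2)!$. Hence for homogeneous $x$ we have
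\begin{equation}\label{grr}
\ch(x^{[n]})=\mu(x)-\frac{1}{2(n-2)!}\,\nu(z_0^*x)+\text{terms of higher degree}.
\end{equation}

\section{Lifting equivalences from the surfaces}\label{lifting}

We now prove the implications (2)$\Rightarrow$(3)$\Rightarrow$(1) of Theorem \ref{main}. We use the following results.

\begin{itemize}
\item[(a)] An equivalence $\Phi:D^b(A)\to D^b(B)$ determines an isometric isomorphism $f$. Let $(x,\xi)\in A\times\hat A$ act on $D^b(A)$ by translation and tensor product. Then $\Phi$ conjugates the action of $(x,\xi)$ to that of $f(x,\xi)$ \cite[\S2]{Or}.
\item[(b)] Let $\left(\begin{smallmatrix}f_1&f_2\\f_3&f_4\end{smallmatrix}\right):Z_1\times\hat Z_1\to Z_2\times\hat Z_2$ be isometric, where $Z_1,Z_2$ are abelian varieties and $f_2$ is an isogeny. The matrix
\[
\begin{pmatrix}f_2^{-1}f_1&-f_2^{-1}\\-\hat f_2^{-1}&f_4f_2^{-1}\end{pmatrix}
\]
is symmetric, so defines a class in $\NS(Z_1\times Z_2)\otimes\Q$. Any simple semihomogeneous bundle with this slope is the kernel of an equivalence $D^b(Z_1)\to D^b(Z_2)$ \cite[\S4]{Or}.
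\item[(c)] If the kernel of an equivalence between two $W$-varieties is linearised for the diagonal action, then it induces an equivalence of the equivariant derived categories \cite{Pl}.
\item[(d)] There is an equivalence $D^b(\K(A))\simeq D^b_W(A\otimes Q)$ \cite{BKR,Ha}; see also \cite[\S6]{Me}.
\end{itemize}

Applying (c) to the Poincar\'e bundle gives
\begin{equation}\label{poincare}
D^b_W(\hat B\otimes P)\simeq D^b_W(B\otimes Q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, (2)$\Rightarrow$(3)]
Let $\Phi$ be as in (2), and let $a,b,c,d$ be the components of the associated $f$. Suppose that $\xi\in\ker d$ has prime order $p$. Then $y=b(\xi)$ has order $p$. Tensoring with $\xi$ fixes $\cO_0$, so translation by $y$ fixes $\Phi(\cO_0)$. A simple object invariant under a cyclic group can be linearised. Hence $\Phi(\cO_0)$ is pulled back from $B/\langle y\rangle$, and $p$ divides its Euler characteristic. It follows that $d$ is an isogeny of degree prime to $n$.

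Choose an integer $k\equiv1$ mod $n$ such that $kd^{-1}$ is a homomorphism. Since $\hat db=\hat bd$, the map $kbd^{-1}$ is symmetric, so $\left(\begin{smallmatrix}1&-kbd^{-1}\\0&1\end{smallmatrix}\right)$ is isometric. Composing $f$ with it replaces $b$ by $(1-k)b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (3)$\Rightarrow$(1)]
The relation $\hat da-\hat bc=1$ shows that $a$ and $d$ are isogenies of degree prime to $n$. This gives the last assertion of the theorem.

Since $Q\subset P$, $nP\subset Q$ and $n$ divides $b$, the map $f\otimes1$ is an isometric isomorphism
\[
(A\otimes Q)\times(\hat A\otimes P)\to(B\otimes Q)\times(\hat B\otimes P).
\]
We apply (b) to $Z_1=A\otimes Q$, $Z_2=\hat B\otimes P$ and $\left(\begin{smallmatrix}c&d\\-a&-b\end{smallmatrix}\right)\otimes1$. Put
\[
\Lambda_0=H_1(A)\oplus H_1(\hat B),\qquad \Lambda=H_1(Z_1\times Z_2)=(H_1(A)\otimes Q)\oplus(H_1(\hat B)\otimes P).
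\]
As an alternating form on $\Lambda$, the required slope is $\omega=\omega_0\otimes\langle\ ,\ \rangle$. Here $\omega_0$ is the form on $\Lambda_0$ with diagonal blocks $d^{-1}c$ and $-bd^{-1}$ and off-diagonal block $-d^{-1}$. At a prime $p$ dividing $n$ the form $\omega_0$ is $p$-integral, and its restriction to $H_1(\hat B)$ is divisible by $n$. So $\omega$ is $p$-integral on $\Lambda$.

Let $\Lambda_0'\subset\Lambda_0$ be maximal among the sublattices of finite index on which $\omega_0$ is integral. Its index is prime to $n$. The lattice $\Lambda'=\Lambda\cap(\Lambda_0'\otimes P)$ is $W$-invariant, and we claim that
\begin{equation}\label{maximal}
\Lambda'=\{\lambda\in\Lambda:\omega(\lambda,\Lambda')\subset\Z\}.
\end{equation}
At primes dividing $n$ both sides equal $\Lambda$. At the other primes $P=Q$ is unimodular, and \eqref{maximal} follows from the maximality of $\Lambda_0'$.

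Choose a basis of $\Lambda_0'$ if $n$ is odd, and a basis of $\Lambda_0$ adapted to its two summands if $n$ is even. Let $\gamma_0$ be the upper triangular part of $\omega_0$ in this basis. Then $\gamma=\gamma_0\otimes\langle\ ,\ \rangle$ is $W$-invariant, is $2$-integral on $\Lambda'$, and satisfies $\gamma-\gamma^t=\omega$. Hence $\lambda\mapsto(-1)^{\gamma(\lambda,\lambda)}$ is a $W$-invariant semicharacter for $\omega$. Let $\pi:Z'\to Z_1\times Z_2$ be the cover with lattice $\Lambda'$. The Appell--Humbert construction now gives a $W$-linearised line bundle $\mathcal L$ of class $\omega$ on $Z'$.

The bundle $\pi_*\mathcal L$ is linearised, and is semihomogeneous of slope $\omega$ \cite[\S5]{Mu}. By \eqref{maximal} no nontrivial deck transformation fixes $\mathcal L$, so $\pi_*\mathcal L$ is simple. Therefore $D^b_W(A\otimes Q)\simeq D^b_W(\hat B\otimes P)$ by (b) and (c). The result follows from \eqref{poincare} and (d).
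\end{proof}

\section{The odd $K$-theory lattice}\label{odd}

The purpose of this section is to define the groups $G_p$ and to prove Theorem \ref{det}.

\subsection{The Lie algebra and its normaliser}

The complex structures on an oriented real $4$-torus form a connected, simply connected space, over which the generalised Kummer manifolds form a smooth family. We use this family to identify their cohomology rings and their $K$-groups. The group $SL_4(\Z)$ then acts on both. Let
\[
L=\{\ch(\kappa)\sqrt{\td\K}:\kappa\in K^1(\K)\}\subset H^{\mathrm{odd}}(\K,\Q).
\]

Let $U$ denote the hyperbolic plane and let $H=H^2(A,\Z)\cong U^3$. Put
\[
\tH=(H\otimes\Q)\oplus V,\qquad V=\Q\alpha\oplus\Q\delta\oplus\Q\beta.
\]
The first sum is orthogonal, and the nonzero products of basis vectors of $V$ are $(\alpha,\beta)=-1$ and $(\delta,\delta)=-2n$. We write $q(x)=\frac12(x,x)$, and we regard $x\wedge y$ as the operator $v\mapsto(x,v)y-(y,v)x$.

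The Lefschetz $\fsl_2$-triples on $H^*(\K,\Q)$ generate a Lie algebra $\fg\cong\so(\tH)$ with the following properties \cite{LL,Ve}; see \cite[\S2]{GKLR}.
\begin{itemize}
\item Up to a fixed sign, $\lambda\wedge\beta$ acts as cup product with $\lambda\in H^2(\K,\Q)$.
\item Up to sign, $\alpha\wedge\beta$ acts on $H^j$ as $j/2-m$.
\item The subalgebra $\so(H^2(\K,\Q))$ acts by derivations of degree $0$, and in the standard way on $H^2$. Its complexification contains the Hodge operator, which acts on $H^{i,j}$ as $i-j$.
\end{itemize}
As the complex structure of the torus varies, the Hodge operators span $\so(H)\otimes\C\cong\fsl_4(\C)$. The Todd class is therefore annihilated by $\so(H)$. For the same reason the map $x\mapsto\ch(x^{[n]})$ and the isomorphisms \eqref{low} are $\so(H)$-equivariant.

The simple algebra $\fg$ acts faithfully on the odd cohomology. As $\dim\tH$ is odd, every automorphism of $\fg$ is induced by a unique element of $SO(\tH)$, and this remains true after extending scalars.

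\begin{definition}
For a prime $p$, let $G_p$ be the image in $SO(\tH\otimes\Q_p)$ of the normaliser of $\fg\otimes\Q_p$ in $GL(L\otimes\Z_p)$.
\end{definition}

The group $G_p$ is compact. It contains the image of $SL_4(\Z)$, and hence the image $\Omega$ of $SL_4(\Z_p)$, which acts on $H_p=H\otimes\Z_p$ by the exterior square and trivially on $V$. Recall that $\Omega$ is the kernel of the spinor norm $SO(H_p)\to\Z_p^\times/\Z_p^{\times2}$.

\begin{theoremdet}\thmdet\end{theoremdet}

An element of determinant $-1$ would exchange two weight spaces of $\so(H)$. We will show that $L$ meets these spaces in lattices of different sizes.

\subsection{Two weight spaces}

The theorem is topological, so we may take $A=E\times F$ to be a product of elliptic curves. Let $x_1,x_2$ and $y_1,y_2$ be oriented bases of $H^1(E,\Z)$ and $H^1(F,\Z)$. Then $H$ has the hyperbolic basis
\[
e_1=y_1y_2,\quad f_1=x_1x_2,\quad e_2=y_1x_1,\quad f_2=x_2y_2,\quad e_3=y_2x_1,\quad f_3=y_1x_2 .
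\]
We take coordinates on the weights of $\so(H)$ in which $e_1,e_2,e_3$ have the standard basis vectors as their weights. Then $y_1$ has weight $(\frac12,\frac12,-\frac12)$ and $e_1x_1$ has weight $(\frac12,\frac12,\frac12)$. Let $M_\pm$ be the subspace of $H^{\mathrm{odd}}(\K,\Q)$ of weight $(m-\frac32,\frac12,\pm\frac12)$.

\begin{lemma}\label{weights}
No weight of $H^{\mathrm{odd}}(\K,\Q)$ has first coordinate greater than $m-\frac32$. Each of $M_\pm$ is the sum of a line in degree $2m-1$ and a line in degree $2m+1$.
\end{lemma}

\begin{proof}
Adjoin to the weights on $H^j$ the further coordinate $j/2-m$, so that they become weights of $\fg$. Their multiplicities are invariant under the Weyl group of type $B_4$, that is, under signed permutations of the four coordinates. In particular we may exchange the first coordinate with the negative of the new one. The first assertion then says that $H^1=0$. The second follows from \eqref{low}, by which $H^3$ has the eight weights $(\pm\frac12,\pm\frac12,\pm\frac12)$, each with multiplicity one.
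\end{proof}

Put $h=\mu(e_1)$ and define
\begin{align*}
\xi_+&=h^{m-2}\mu(e_1x_1), & \eta_+&=\frac1n\,\mu(e_3)\,\xi_-,\\
\xi_-&=\frac{1}{2(n-2)!}\,h^{m-2}\nu(z_0^*y_1), & \eta_-&=\mu(f_3)\,\xi_+ .
\end{align*}
The classes $\xi_\pm$ and $\eta_\pm$ lie in $M_\pm$, in degrees $2m-1$ and $2m+1$ respectively. The factor $1/n$ in $\eta_+$ is the source of the asymmetry.

\begin{lemma}\label{lower}
The lattice $L\cap M_+$ contains $\eta_+$, and contains an element whose component of degree $2m-1$ is $\xi_+$.
\end{lemma}

\begin{proof}
Let $u=e_1^{[n]}\in K^0(\K)$ and $v=(e_1x_1)^{[n]}\in K^1(\K)$. The Mukai vector of $u^{m-2}v$ has the weight of $M_+$, and by \eqref{grr} its lowest term is $\xi_+$.

Next we compute $\eta_+$ in the sector of $s$. The lattice $Q^s$ has rank $m-1$. Let $\varpi\in H^{2m-2}(X^s,\Z)$ be the pullback of the class of a point of $F\otimes Q^s$. By Lemma \ref{disc},
\[
h^{m-1}=(m-1)!\,2n\,\varpi\qquad\text{on }X^s .
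\]
In particular $h^{m-1}z_0^*y_1=0$. Apply to this relation the derivation of $H^*(X^s)$ induced by the endomorphism of $H^1(A)$ which sends $y_1$ to $x_1$ and kills the other basis vectors. It sends $h$ to $-\mu(e_3)$, so
\[
(m-1)\,\mu(e_3)h^{m-2}z_0^*y_1=h^{m-1}z_0^*x_1 .
\]
Applying $\nu$ we obtain
\[
\eta_+=\frac1{n-2}\,\nu(\varpi\, z_0^*x_1).
\]

Suppose first that $n=3$. Then $\varpi=z_0^*e_1$, and the odd cohomology lies in degrees $3$ and $5$. So \eqref{grr} reads $\ch(v)=\xi_+-\frac12\eta_+$. Complex conjugation changes the relative sign of these two terms. Hence one of $v\pm\bar v$ has Chern character, and so Mukai vector, equal to $-\eta_+$.

Now suppose that $n\geq4$, and consider $\kappa=(\lambda^2u+u)\,u^{m-3}v$. We have
\[
\ch(\lambda^2u+u)=\tfrac12\ch(u)^2+\sum_{j\geq2}(1-2^{j-1})\ch_j(u).
\]
The first term contributes to $\ch(\kappa)$ a class whose weight has first coordinate $m-\frac12$, and this vanishes by Lemma \ref{weights}. The other terms contribute classes in $M_+$ of degree at least $2m+1$. By Lemma \ref{weights} and \eqref{grr}, the Mukai vector of $\kappa$ is therefore exactly
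\[
-\ch_2(u)\,h^{m-3}\mu(e_1x_1)=\frac1{2(n-2)!}\sum_{i=3}^n\nu\bigl(z_0^*e_1\cdot z_i^*e_1\cdot h^{m-3}\cdot z_i^*x_1\bigr).
\]
The map $(z_0,z_i):Q^s\to\Z^2$ is surjective. Its kernel is a root lattice of type $A_{n-4}$, with determinant $n-3$. Hence $z_0^*e_1\cdot z_i^*e_1\cdot h^{m-3}=(n-3)!\,\varpi$. Since $\sum_{i\geq3}z_i=-2z_0$, the Mukai vector is $-\eta_+$.
\end{proof}

For the bound in the other direction we restrict to test varieties. Recall that on a finite complex with torsion-free cohomology, the lowest term of a Chern character is integral. We use the symmetric powers $F^{(k)}$. The sum $\sigma:F^{(k)}\to F$ is a projective bundle, and the class $\theta$ of the divisor $0+F^{(k-1)}$ restricts to the hyperplane class on its fibres.

\begin{lemma}\label{upper}
The classes $\xi_-$ and $\eta_-$ are nonzero. If $t\xi_-+t'\eta_-\in L$ then $t\in\Z$, and if $t\eta_-\in L$ then $t\in\Z$.
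\end{lemma}

\begin{proof}
Fix $o\in E$ with $no\neq0$. Map $F^{(m)}$ to $\K$ by sending a divisor $\Delta$ to the disjoint union of $\{o\}\times\Delta$ and the point $(-mo,-\sigma(\Delta))$. The class of the universal divisor in $F\times F^{(m)}$ is the sum of $me_1$, of $\theta$, and of a mixed K\"unneth term which induces $\pm\sigma^*$ on $H^1(F)$. By Riemann--Roch, the divisor $\Delta$ contributes $\pm\exp(-\theta)\,\sigma^*y_1$ to the pullback of $\ch(y_1^{[n]})$. The remaining point contributes only in degree $1$. Comparing with \eqref{grr} in degree $3$, and noting that $h$ pulls back to $\theta+\sigma^*e_1$, we find that
\[
\int_{F^{(m)}}\xi_-\cdot\sigma^*y_2=\pm\int_{F^{(m)}}\theta^{m-1}\sigma^*e_1=\pm1 .
\]
This proves the assertions about $\xi_-$.

For $\eta_-$ let $Y=F^{(m-1)}\times A$. Map $Y$ to $X/W$ by sending $(\Delta,z)$ to the cycle made up of $\{0\}\times\Delta$, the point $z$ and the point $-z-(0,\sigma(\Delta))$. Let $x_i,y_i$ also denote the classes pulled back from the factor $A$, and put $y_i'=y_i+\sigma^*y_i$. On $Y$ we have
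\[
\mu(e_1x_1)=(y_1y_2-y_1'y_2')x_1,\qquad \mu(f_3)=(y_1+y_1')x_2,\qquad h=\theta+y_1y_2+y_1'y_2' .
\]
Thus $\mu(f_3)\mu(e_1x_1)y_2=\pm y_1y_2y_1'y_2'x_1x_2$. Up to sign this is the class of a fibre $\mathbb P^{m-2}$ of $Y\to F\times A$, so
\[
\int_Y\eta_-\cdot y_2=\pm1 .
\]
The general point of $Y$ gives a reduced cycle. There is therefore a birational morphism $Y'\to Y$, with $Y'$ smooth and projective, such that $Y'\to X/W$ lifts to $\K$. In particular $\eta_-$ is nonzero on $\K$. Given a class in $K^1(\K)$ with Mukai vector $t\eta_-$, pull it back to $Y'$ and push it forward to $Y$. The lowest term of the resulting Chern character is $t\eta_-$. The cohomology of $Y$ is torsion-free, so $t\in\Z$.
\end{proof}

As $\eta_-\neq0$ we have $\xi_+\neq0$. Also $\xi_-$ has weight $-1$ for the $\fsl_2$-triple whose raising operator is $e_3\wedge\beta$, so $\eta_+\neq0$. Hence $\xi_\pm,\eta_\pm$ is a basis of $M_\pm$.

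\begin{proof}[Proof of Theorem \ref{det}]
For $x\in V$ the Lie algebra provides maps
\[
e_3\wedge x:M_-\to M_+,\qquad f_3\wedge x:M_+\to M_- .
\]
Determinants of maps between these spaces will be taken with respect to fixed bases of the lattices $L\cap M_\pm$.

The algebra $\so(V)\cong\fsl_2$ commutes with $\so(H)$ and contains the degree operator. By Lemma \ref{weights}, each of $M_\pm$ is its irreducible module of dimension $2$. Let $J:M_-\to M_+$ be an isomorphism of modules. It preserves degrees, so $J\xi_-=j_1\xi_+$ and $J\eta_-=j_2\eta_+$ for some $j_1,j_2\in\Q$. Lemmas \ref{lower} and \ref{upper} give
\[
\det J\in j_1j_2\Z .
\]

The module $V$ is the adjoint representation, which occurs once in $\Hom(M_-,M_+)$. Since $f_3\wedge\beta$ is nonzero on $M_+$, there is a constant $k$ such that
\[
e_3\wedge x=k\,J\circ(f_3\wedge x)\circ J\qquad\text{for all }x\in V .
\]
Moreover $x\mapsto J\circ(f_3\wedge x)$ is a nonzero multiple of the embedding of $\fsl_2$ in $\End(M_+)$, so $\det(f_3\wedge x)$ is a nonzero constant multiple of $q(x)$. Taking $x=\beta$ and evaluating on $\xi_-$ gives $n=kj_1j_2$. Therefore
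\begin{equation}\label{ratio}
\det(e_3\wedge x)=(k\det J)^2\det(f_3\wedge x),\qquad\text{where }k\det J\in n\Z .
\end{equation}

Suppose that $g\in G_p$ preserves $H_p$ and has determinant $-1$ there. Every spinor norm is attained on the plane spanned by $e_3,f_3$. After multiplying $g$ by an element of $\Omega$, we may thus assume that it fixes $e_1,f_1,e_2,f_2$, and that $ge_3=tf_3$ and $gf_3=t^{-1}e_3$ for a unit $t$. Let $\phi$ be an automorphism of $L\otimes\Z_p$ inducing $g$. Then $\phi$ exchanges the two lattices $(L\cap M_\pm)\otimes\Z_p$, and
\[
\phi\circ(e_3\wedge x)=t\,(f_3\wedge gx)\circ\phi .
\]
Since $g$ preserves $V\otimes\Q_p$ and $q(gx)=q(x)$, the determinants of $e_3\wedge x$ and $f_3\wedge x$ have the same $p$-adic valuation. As $p$ divides $n$, this contradicts \eqref{ratio} for any $x$ with $q(x)\neq0$.
\end{proof}

\section{Compact groups containing $SL_4(\Z_p)$}\label{groups}

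Theorem \ref{det} concerns only the stabiliser of $H_p$. In this section we extend it to the whole of $G_p$, using the familiar technique of extracting transvections by commutators.

An isometry of a split even-dimensional quadratic space over a field is \emph{proper} if it preserves each of the two families of maximal totally singular subspaces. An isometry of $U^k\otimes\Z_p$ has determinant $1$ if and only if its reduction mod $p$ is proper; this holds also for $p=2$. We write $x=x_H+x_V$ for the two components of a vector in $\tH\otimes\Q_p$.

\begin{proposition}\label{reduction}
Let $p$ be a prime and let $g\in G_p$.
\begin{enumerate}
\item We have $(gx)_H\in H_p$ for all $x\in H_p$.
\item If $p$ divides $n$ then $x\mapsto(gx)_H$ reduces to a proper isometry $\bar g$ of $H/pH$.
\end{enumerate}
\end{proposition}

For $e$ isotropic and $u\perp e$, the Eichler transvection $\tau(e,u)$ is the isometry
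\[
v\mapsto v+(e,v)u-(u,v)e-q(u)(e,v)e .
\]
It is additive in $u$, and $g\tau(e,u)g^{-1}=\tau(ge,gu)$. The group $\Omega$ is transitive on the primitive isotropic vectors $e\in H_p$, and it contains $\tau(e,u)$ whenever $u\in H_p$.

\begin{proof}[Proof of Proposition \ref{reduction}(1)]
As $G_p$ is compact, its $\Z_p$-span is a ring whose elements have integral trace. This ring contains $x\wedge y=\tau(x,y)-1$ for any two orthogonal members $x,y$ of our hyperbolic basis. Given orthogonal members $x,y$, possibly equal, choose a pair $e_j,f_j$ containing neither. Then $(e_j\wedge y)(x\wedge f_j)$ is the operator $v\mapsto(x,v)y$. These operators are all the off-diagonal matrix units, so the ring contains $\End(H_p)$, extended by zero on $V$. Taking the trace of $g$ against a matrix unit shows that $(gH_p,H_p)\subset\Z_p$.
\end{proof}

It follows that $\sum_{g\in G_p}gH_p$ is a $G_p$-invariant lattice on which $q$ is integral. Since $H_p$ is unimodular, this lattice has the form $H_p\oplus N$ with $N\subset V\otimes\Q_p$ of rank at most $3$.

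\begin{lemma}\label{extract}
If $e\in H_p$ is primitive and isotropic and $u\in N$, then $\tau(e,u)\in G_p$.
\end{lemma}

\begin{proof}
The set $N_0$ of $u\in N$ with $\tau(e,u)\in G_p$ is a closed subgroup, hence a $\Z_p$-module. Conjugating by $\Omega$ shows that it does not depend on $e$. Fix $g\in G_p$. We must show that $y_V\in N_0$ for all $y\in gH_p$. The lattice $gH_p$ is unimodular, so is a direct summand of $H_p\oplus N$. Modulo $p$, its projection to $H/pH$ therefore has kernel of dimension at most $3$.

Call $y\in gH_p$ \emph{good} if $y$ is isotropic and $y_H$ is primitive. We first check that the good vectors span $gH_p$. Take a hyperbolic basis $e_i',f_i'$ of $gH_p$. Some member is good, say $e_1'$. For each member $w$ with index $2$ or $3$, one of $w$ and $w+e_1'$ is good. Finally, one of
\[
f_1',\quad f_1'+e_2',\quad f_1'+f_2',\quad f_1'+e_1'+e_2'-f_2'
\]
is good, because these isotropic vectors have $e_1'$ in their span.

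Now let $y$ be good. Its orthogonal complement in $gH_p$ has a basis of five isotropic vectors, whose projections to $H/pH$ span a space of dimension at least $2$. So there is an isotropic $x\in gH_p$, orthogonal to $y$, with $x_H,y_H$ independent mod $p$. The transvection $\tau=\tau(x,y)$ lies in $g\Omega g^{-1}\subset G_p$.

Every even lattice of rank $2$, degenerate or not, embeds primitively in $U^2$. By Witt's theorem over $\Z_p$ \cite[\S4]{Kn}, an isometry between primitive sublattices of $H_p$ extends to $H_p$. Hence there is an orthogonal decomposition $H_p=H'\oplus H''$ with $H'$ a hyperbolic plane and $x_H,y_H\in H''$. Take $e\in H'$ primitive and isotropic, and take $w\in H''$ with $(w,x)=1$ and $(w,y)=0$. Then $\tau e=e$ and $\tau w=w+y$, so
\[
\tau(e,y_V)=\tau\,\tau(e,w)\,\tau^{-1}\,\tau(e,-w-y_H)\in G_p .\qedhere
\]
\end{proof}

\begin{lemma}\label{move}
For each $g\in G_p$ there is a product $\gamma$ of the transvections in Lemma \ref{extract} such that $\gamma gH_p=H_p$.
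\end{lemma}

\begin{proof}
We move one hyperbolic plane at a time. Suppose that $H_p=H'\oplus H''$ is an orthogonal decomposition into sums of hyperbolic planes, with $H'\subset gH_p$ and $H''\neq0$. By Witt's theorem there is a hyperbolic pair $x,y\in gH_p$ orthogonal to $H'$, so that $x,y\in H''\oplus N$. We keep the names $x,y$ for their images under the following moves, each of which fixes $H'$ pointwise.

If $x_H$ is not primitive then $(x_V,y_V)$ is a unit. In that case we apply $\tau(e,y_V)$, for any primitive isotropic $e\in H''$, and this makes $x_H$ primitive. We can then choose a primitive isotropic $e\in H''$ with $(e,x)=1$, and $\tau(e,-x_V)$ moves $x$ into $H''$. Lastly $\tau(x,-y_V)$ fixes $x$ and moves $y$ into $H''$. We may now enlarge $H'$ by the span of $x,y$. After three such steps $H'=H_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}(2)]
Suppose that $u\in N$ and that $t=q(u)$ is a unit. By Lemma \ref{extract}, the group $G_p$ contains
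\[
\tau(e_3,u)\,\tau(f_3,u/t)\,\tau(e_3,u).
\]
This element fixes $e_1,f_1,e_2,f_2$, and sends $e_3$ to $-f_3/t$ and $f_3$ to $-te_3$, contrary to Theorem \ref{det}. Hence $q(N)\subset p\Z_p$.

The image of $N$ is therefore the radical of the reduction of $H_p\oplus N$ mod $p$, and $q$ vanishes on it. So $g\mapsto\bar g$ is a homomorphism from $G_p$ to the isometry group of $H/pH$. It is trivial on the transvections in Lemma \ref{extract}. By Theorem \ref{det} it takes proper values on the stabiliser of $H_p$. The result follows from Lemma \ref{move}.
\end{proof}

\section{Recovering an equivalence of the surfaces}\label{recover}

We can now complete the proof of Theorem \ref{main}. The Mukai lattice of an abelian surface is its even cohomology $H\oplus U$, with $q(r,c,\chi)=q(c)-r\chi$. For two surfaces, an orientation preserving identification of first cohomology identifies the Mukai lattices. The determinant of an isometry between them does not depend on this choice. We use the following results.

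\begin{itemize}
\item[(e)] The isomorphism on rational cohomology induced by a derived equivalence of projective hyperk\"ahler manifolds conjugates one algebra $\fg$ onto the other \cite[Theorem A]{Ta}.
\item[(f)] An isometry between primitive nondegenerate sublattices of an even unimodular lattice extends to the whole lattice if their orthogonal complements contain $U$ \cite[\S1.14]{Ni}.
\item[(g)] A derived equivalence of abelian surfaces induces a Hodge isometry of Mukai lattices. It is given by a half-spin representation, so has determinant $1$ \cite[\S4.3]{GLO}.
\item[(h)] Let $v$ be an isotropic algebraic Mukai vector of positive rank on $B$, which has product $1$ with some algebraic vector. Then there is an abelian surface $B'$ and an equivalence $D^b(B')\to D^b(B)$ taking skyscraper sheaves to sheaves with Mukai vector $v$. This is due to Mukai; see \cite[\S5]{BM}.
\item[(i)] If there is a Hodge isometry $H^2(A,\Z)\to H^2(B',\Z)$ of determinant $1$ then $A\cong B'$ \cite[Theorem 1]{Sh}.
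\end{itemize}

The next observation will be used twice. Let $S$ be an abelian surface and $p$ a prime. Write bars for reduction mod $p$, and put $R=\overline{\NS(S)}\subset\bar H$. As $H$ is unimodular, $\bar T_S$ is the orthogonal complement of $R$ in $\bar H$. Suppose that $R$ is totally singular. Then $R\subset\bar T_S$, and in $\bar H\oplus\bar U$ we have
\begin{equation}\label{split}
R^\perp/R=(\bar T_S/R)\oplus\bar U .
\end{equation}
By considering maximal totally singular subspaces containing $R$, one sees that an isometry preserving $R$ is proper if and only if it is proper on $R^\perp/R$.

\begin{proof}[Proof of Theorem \ref{main}, (1)$\Rightarrow$(2)]
Identify $A$ and $B$ as oriented real tori. An equivalence $D^b(\K(A))\to D^b(\K(B))$ has a Fourier--Mukai kernel, which acts compatibly on topological $K$-theory and on cohomology. Its action on cohomology thus preserves $L$, and it intertwines the two Hodge operators. By (e) it induces an element $g\in SO(\tH)$. This element lies in every $G_p$ and takes $H^{2,0}(A)$ to $H^{2,0}(B)$.

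It follows that $g(T_A\otimes\Q)=T_B\otimes\Q$. Applying Proposition \ref{reduction}(1) to $g$ and $g^{-1}$ at every prime gives $g(T_A)=T_B$. By (f), the restriction of $g$ to $T_A$ extends to a Hodge isometry $\psi$ of Mukai lattices. Composing with a reflection of $U$ if necessary, we arrange that $\det\psi=1$. Put
\[
v=\psi(0,0,1)=(r,c,\chi).
\]
This is an isotropic algebraic vector on $B$, and it has product $1$ with the algebraic vector $\psi(-1,0,0)$.

We claim that for each prime $p$ dividing $n$ there is a class $\ell\in\NS(B)$ with
\begin{equation}\label{twist}
\chi+(c,\ell)+r\,q(\ell)\not\equiv0\pmod p .
\end{equation}
Suppose not. Then $\chi\equiv0$, and $(c,\ell)\equiv-rq(\ell)$ for all $\ell$. If $r\equiv0$ then $v$ is orthogonal mod $p$ to every algebraic vector, which is false. So $r\not\equiv0$, and $q$ is additive on $R=\overline{\NS(B)}$. The bilinear form therefore vanishes on $R$. Hence $(c,\ell)\equiv0$, and so $q(\ell)\equiv0$, for all $\ell$. Thus $R$ is totally singular.

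Consider the isometry $k=\bar\psi\circ(\bar g\oplus1)^{-1}$ of $\bar H\oplus\bar U$. It is proper by Proposition \ref{reduction}(2), and it fixes $\bar T_B$ pointwise. In \eqref{split} it is trivial on the first summand, so it preserves the second and is proper there. A proper isometry of $\bar U$ preserves both singular lines. Hence $\bar v=k(0,0,1)$ is congruent mod $R$ to a nonzero multiple of $(0,0,1)$. This contradicts $\chi\equiv0$ and proves the claim.

By the Chinese remainder theorem, a single $\ell$ satisfies \eqref{twist} for all $p$ dividing $n$. Composing $\psi$ with multiplication by $\exp(\ell)$, we may assume that $\chi$ is prime to $n$. Next compose with $\tau((1,0,0),\ell')$ for $\ell'$ sufficiently ample, which leaves $\chi$ unchanged and makes $r$ nonzero. Changing the sign of $\psi$ if necessary, we have $r>0$. Throughout, $\psi$ remains a Hodge isometry of determinant $1$.

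Let $\Psi:D^b(B')\to D^b(B)$ be given by (h), and let $\Psi^H$ be its action on Mukai lattices. By (g), $(\Psi^H)^{-1}\psi$ has determinant $1$. It fixes $v_0=(0,0,1)$, so it induces on $v_0^\perp/\Z v_0$ a Hodge isometry $H^2(A,\Z)\to H^2(B',\Z)$ of determinant $1$. By (i) we have $A\cong B'$, and $\Psi$ is the required equivalence.
\end{proof}

\section{Applications}\label{applications}

\subsection{Namikawa's question}

\begin{theoremdual}\thmdual\end{theoremdual}

\begin{proof}
The Poincar\'e bundle gives an equivalence $D^b(\hat A)\to D^b(A)$ taking $\cO_0$ to $\cO_A$. Suppose that $A$ has a polarisation of degree prime to $n$. Tensoring with it gives an equivalence as in Theorem \ref{main}(2). This direction needs no hypothesis on $T_A$.

Conversely suppose that $\K(\hat A)$ and $\K(A)$ are derived equivalent. By Theorem \ref{main}, some autoequivalence of $D^b(A)$ takes $\cO_A$ to an object with Euler characteristic prime to $n$. Let $k$ be its action on the Mukai lattice. It suffices to show that $R=\overline{\NS(A)}$ is not totally singular for any prime $p$ dividing $n$. Indeed the Chinese remainder theorem then gives a class $\ell$ with $q(\ell)$ prime to $n$, and adding $n$ times a sufficiently ample class makes $\ell$ ample.

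Suppose that $R$ is totally singular. The isometry $k$ preserves $T_A$ and the algebraic lattice, so it preserves both summands of \eqref{split}. It moves the line through $(1,0,0)$ in $\bar U$, so is improper on $\bar U$. By (g) it is then improper on $\bar T_A/R$.

The Hodge structure $T_A$ is irreducible and polarised, so $k$ acts on it as a root of unity. Replacing $k$ by an odd power, we may assume that its order on $T_A$ is a power of $2$. This order is not $1$ or $2$, since $\pm1$ are proper. As $T_A$ has rank at most $5$, the order is $4$ or $8$ and the rank is even. Since $1\leq\dim R\leq3$, the rank is $4$ and $\bar T_A/R$ is a hyperbolic plane. The isometry $k$ exchanges its two singular lines, so $k^2=1$ on this plane and $(x,kx)\neq0$ for some $x$ in it.

If the order is $4$ then $k^2=-1$ on $T_A$, so $(x,kx)=0$ for all $x$, a contradiction. So the order is $8$. Then $k^4=-1$ on $T_A$, which forces $p=2$. This case is excluded by the hypothesis.
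\end{proof}

\begin{example}
Let $\NS(A)$ be generated by a polarisation of degree $D$. Then $T_A$ has rank $5$, so Theorem \ref{dual} applies for every $n\geq3$:
\[
D^b(\K(A))\simeq D^b(\K(\hat A))\iff\gcd(n,D)=1 .
\]
For $n=D=3$ we obtain two deformation equivalent hyperk\"ahler fourfolds which have Hodge isometric integral second cohomology but are not derived equivalent. They are the Albanese fibres of $A^{[3]}$ and $\hat A^{[3]}$, which are derived equivalent by \cite{Pl}. By \eqref{poincare}, the Langlands dual orbifolds $[A\otimes Q/W]$ and $[A\otimes P/W]$ are likewise derived equivalent exactly when $\gcd(n,D)=1$.
\end{example}

\subsection{Surfaces determined by their Kummer categories}

\begin{theoremrigid}\thmrigid\end{theoremrigid}

\begin{proof}
Let $f$ be as in Theorem \ref{main}(3). An abelian surface of Picard number $1$ has endomorphism ring $\Z$, so $\Hom(A,B)$ is generated by a single isogeny $a_0$. The component $a$ is a multiple of $a_0$, so the degree of $a_0$ is prime to $n$.

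Let $p$ be a prime not dividing $n$. Then $p$ does not divide $D$, so the polarisation $\lambda:A\to\hat A$ is an isomorphism on $p$-adic Tate modules. The map $(a,b):A\times\hat A\to B$ is surjective on Tate modules, and both $a$ and $b\lambda$ are multiples of $a_0$. Hence $a_0$ is surjective on $p$-adic Tate modules, and $p$ does not divide its degree. So $a_0$ is an isomorphism.
\end{proof}

By contrast, if $D$ has $j$ prime factors then there are $2^j$ pairwise non-isomorphic abelian surfaces with the same derived category as $A$ \cite[\S4]{Or}.

\end{document}
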